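\documentclass[preprint,aps]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\db}{\bar\partial}
\begin{document}

\title{A microscopic derivation of fracton statistics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the fractal distribution function and the fractal von Neumann
entropy of every universal class $1\le h<2$, rational or irrational, from the
Schr\"odinger operator of charge-flux particles in a uniform magnetic field
opposed to their fluxes. No statistical weight is postulated, and no projection
onto the lowest Landau level is made. We prove that in the thermodynamic limit
the pressure, density and entropy take the Haldane--Wu form, with errors
exponentially small in the ratio of the cyclotron energy to the temperature.
We also prove that the gas is incompressible at filling $1/(2-h)$, where the
chemical potential jumps by at least $2-h$ times the cyclotron energy. The main
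tool is a bound on the number of many-body states below any energy, obtained by
iterating the Bochner--Kodaira identity.

\medskip
\noindent keywords: Anyons; exclusion statistics; fractal distribution
function; incompressibility.
\end{abstract}

\maketitle

\section{Introduction}

We take up four notions from da Cruz's description of fractons \cite{Cruz}: the
statistical weight, the fractal distribution function, the fractal von Neumann
entropy and the fractal index. Our aim is to obtain them from the quantum
mechanics of the particles.

A fracton, or anyon, is a planar particle made of a charge and a magnetic flux.
Its spin $s$ may be any real number. If $\nu$ is the distance from $2s$ to the
nearest even integer, the particle belongs to the class $h=2-\nu$. We exclude
only the bosons, so that $0<\nu\le1$, and we write $\gamma=h-1=1-\nu$. In
\cite{Cruz} the weight of $N$ particles in $G$ states is assumed to be
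\begin{equation}\label{weight}
{\cal W}=\binom{G+\gamma(N-1)}{N}.
\end{equation}
Maximizing the entropy then gives the distribution
\begin{equation}\label{dist}
n[h]=\frac1{{\cal Y}-h},\qquad \xi=({\cal Y}-1)^{h-1}({\cal Y}-2)^{2-h},
\end{equation}
where $\xi=e^{\beta(\epsilon-\mu)}$, and the entropy per state
\begin{equation}\label{entropy}
{\cal S}[h,n]=(1+\gamma n)\ln(1+\gamma n)-n\ln n-(1-\nu n)\ln(1-\nu n).
\end{equation}
These are the formulas of Haldane's exclusion statistics with parameter $\nu$
\cite{Haldane,Wu}.

Put $x=-\ln\xi$ and define $\lambda=\lambda(x)>1$ by
\begin{equation}\label{lambda}
e^x=(\lambda-1)\lambda^{-\gamma}.
\end{equation}
Then ${\cal Y}=2+1/(\lambda-1)$ and $e^x\le\lambda^\nu$. With $n=n[h]$, direct
calculation gives
\begin{equation}\label{calc}
\begin{gathered}
(\ln\lambda)'=n=\frac{\lambda-1}{1+\nu(\lambda-1)}<\frac1\nu,\qquad
{\cal S}[h,n]=\ln\lambda-xn,\\
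0<(\ln\lambda)''=n(1-\nu n)(1+\gamma n)\le\nu^{-2}.
\end{gathered}
\end{equation}

The closest earlier work is that of Dasni\`eres de Veigy and Ouvry \cite{DO}.
They found the pressure $\ln\lambda$ for anyons in a strong magnetic field by
keeping only the exactly known states of the lowest Landau level. Li and Ouvry
\cite{LO} counted those states on closed surfaces. The remaining states are
mostly unknown. Their neglect has rested on a cyclotron gap supported by
perturbative, semiclassical and few-body evidence \cite{DO,Ouvry}. Even a proof
of this gap would not suffice, because at any positive temperature the number
of excitations grows with the area. On the rigorous side there are energy
inequalities \cite{LSol,LS} and, very recently, the thermodynamic limit of the
ground state energy without a field \cite{AFS}. The problem of connecting
exchange statistics with exclusion statistics is reviewed in \cite{Lundholm}.
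To our knowledge, Eqs.~(\ref{dist},\ref{entropy}) have not been derived from
the full Hamiltonian for any $0<\nu<1$.

This Hamiltonian is
\begin{equation}\label{H}
H_N=\sum_{j=1}^N\biggl[\frac14\Bigl(-i\nabla_j-{\bf r}_j^\perp
+\nu\sum_{k\ne j}\frac{({\bf r}_j-{\bf r}_k)^\perp}{|{\bf r}_j-{\bf r}_k|^2}
\Bigr)^2-\frac12\biggr].
\end{equation}
In a bounded open set $\Omega$ we take the Friedrichs extension from smooth
symmetric functions compactly supported in $\Omega^N$ away from coincidences.
In our units the cyclotron energy is $1$, the lowest Landau level is at
$\epsilon=0$, and a flux quantum occupies the area $\pi$. Thus $x=\beta\mu$,
and large $\beta$ means a strong field or a low temperature. A shift of $2s$ by
$2$ is a gauge transformation, and complex conjugation reverses both $s$ and
the field. So (\ref{H}) describes every spin of the class $h$, with the field
opposed to the reduced flux $\nu$.

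Let $\Lambda_L$ be an open square of side $L$, and define
\begin{equation}
\Xi(\Omega)=\sum_{N\ge0}e^{xN}\Tr e^{-\beta H_N},\qquad
P_L=\frac{\pi}{L^2}\ln\Xi(\Lambda_L),\qquad P=\lim_{L\to\infty}P_L .
\end{equation}
We denote by $n_L$ and ${\cal S}_L$ the mean particle number and the von
Neumann entropy of the grand canonical Gibbs state in $\Lambda_L$, both divided
by the number $L^2/\pi$ of flux quanta. Our main result is the following.

\medskip
{\bf Theorem 1}: {\it Let $0<\nu\le1$. There are $c,C>0$, depending only on
$\nu$, such that if $\beta\ge1$ and $\delta:=\beta^3\lambda(x)e^{-\beta}\le c$,
then}
\begin{gather}
0\le P(\beta,x)-\ln\lambda(x)\le C\delta^{1/2},\label{mainP}\\
\limsup_{L\to\infty}\bigl|n_L-n[h]\bigr|\le C\delta^{1/4},\label{mainn}\\
\limsup_{L\to\infty}\bigl|{\cal S}_L-{\cal S}[h,n[h]]\bigr|
\le C(\beta+|x|)\,\delta^{1/4}.\label{mainS}
\end{gather}

The volume becomes infinite first, at fixed temperature. The parameter $\delta$
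is exponentially small in $\beta$ when $\xi$ is fixed. It is also exponentially
small when $\mu<\nu$ is fixed, and this yields a quantum Hall plateau
(Theorem 3).

The proof has three steps. We first count all the states, excited or not, on a
closed convex surface. We then transfer the count to a square cell pierced by
arbitrarily placed fluxes. Finally we cut the plane into exponentially large
cells, and treat the particles near the cuts as fluxes of this kind.

\section{Charge-flux systems}

We need to allow fixed fluxes of strength $\nu$ at points $w_1,\dots,w_m$. They
enter (\ref{H}) as further terms in the sum over $k$, and the test functions
must vanish near them. The partition function is then written $\Xi(\Omega;w)$.
In complex coordinates let
\begin{equation}\label{Phi}
D=\prod_{j<k}(z_j-z_k)\prod_{j,b}(z_j-w_b),\qquad
\Phi^{\rm pl}=\sum_j|z_j|^2+\gamma\ln|D|^2 .
\end{equation}
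Where $D\ne0$, the $j$th term of the Hamiltonian equals $a_j^\dagger a_j$, with
$a_j=\db_j+z_j/2-\nu\,\db_j\ln|D|$. We substitute
$\psi=e^{-\Phi^{\rm pl}/2}(|D|/D)F$. Then $F$ is antisymmetric, and
\begin{equation}\label{form}
\|\psi\|^2=\int|F|^2e^{-\Phi^{\rm pl}},\qquad
\langle\psi,H_N\psi\rangle=\sum_j\int|\db_jF|^2e^{-\Phi^{\rm pl}}\ge0 .
\end{equation}
Since $\gamma\ge0$, the term $\gamma\ln|D|^2$ is plurisubharmonic. This is the
reason for using the fermionic gauge, and it is where the orientation of the
field matters.

We shall use three standard properties.

\medskip
P1. {\it Separate cells.} Confine $N_i$ particles to $\Omega_i$, where the
$\Omega_i$ are disjoint convex open sets. The angle $\arg(z_j-z_k)$ between
particles in different sets has a smooth branch. So does $\arg(z_j-w_b)$ when
$w_b$ is outside the set containing $z_j$. These couplings can be gauged away,
as in \cite{LS}. The Hamiltonian becomes a sum of independent ones, each
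containing only the fixed fluxes of its own set. Translating a set together
with its fluxes does not change the spectrum.

By the min-max principle, $\Xi(\Omega)\ge\prod_i\Xi(\Omega_i)$ if all
$\Omega_i\subset\Omega$. In particular
$\Xi(\Lambda_L)\ge\Xi(\Lambda_\ell)^{\lfloor L/\ell\rfloor^2}$. Hence the limit
$P$ exists in $[0,\infty]$ and equals $\sup_LP_L$.

\medskip
P2. {\it Diamagnetic inequality.} A Dirichlet magnetic heat kernel is bounded
in modulus by the free heat kernel \cite{HS}. For $-\nabla^2/4$ at time $1$ the
latter is $k(z)=\pi^{-1}e^{-|z|^2}$. Let $R(z',z)$ be the kernel of
$e^{-H_N/2}$, including the symmetrizer. The semigroup property of the free
kernel gives, for any fixed fluxes,
\begin{equation}\label{dia}
\int|R(z',z)|^2dz'\le e^{N/2}k_N(z),\qquad
k_N(z)=\frac1{N!}\sum_{\sigma\in S_N}\prod_jk(z_{\sigma(j)}-z_j).
\end{equation}
Hence $\Tr e^{-H_N}\le e^{N/2}b_N(\Omega)$, where
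$b_N(\Omega)=\int_{\Omega^N}k_N$. The operator $k_\Omega$ on $L^2(\Omega)$ with
kernel $k(z-z')$ lies between $0$ and $1$ and has trace $|\Omega|/\pi$.
Therefore
\begin{equation}\label{bose}
\sum_N\tau^Nb_N(\Omega)=\det(1-\tau k_\Omega)^{-1}\le e^{2\tau|\Omega|/\pi},
\qquad 0\le\tau\le\tfrac12 .
\end{equation}

\medskip
P3. {\it Golden--Thompson inequality.} If $A,B\ge0$ are self-adjoint and their
form sum is densely defined, then
$\Tr e^{-(A+B)}\le\|e^{-A/2}e^{-B/2}\|^2_{\rm HS}$, where the norm is the
Hilbert--Schmidt norm \cite{GT}.

\section{Statistical weight}

Let $X$ be the Riemann sphere with a smooth metric $\rho(z)|dz|^2$ of
nonnegative curvature, which means $-\partial\db\ln\rho\ge0$. Write
$\rho_j=\rho(z_j)$. We call $\Phi(z_1,\dots,z_N)$ an {\it admissible weight} of
degrees $d_1,\dots,d_N\in\{0,1,2,\dots\}$ if
$\Phi-\sum_jd_j\ln(1+|z_j|^2)$ is real and smooth on $X^N$ and
\begin{equation}\label{adm}
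(\partial_j\db_k\Phi)_{j,k}\ge\operatorname{diag}(\rho_1,\dots,\rho_N).
\end{equation}
Thus $e^{-\Phi}$ is a Hermitian metric on the line bundle
${\cal O}(d_1,\dots,d_N)$. For sections of this bundle put
\begin{equation}
\|F\|_\Phi^2=\int|F|^2e^{-\Psi},\qquad
Q_\Phi(F)=\sum_j\int\rho_j^{-1}|\db_jF|^2e^{-\Psi},\qquad
\Psi=\Phi-\sum_j\ln\rho_j ,
\end{equation}
with Lebesgue measure understood. The operator $\Box$ of the form $Q_\Phi$ is
elliptic on a compact manifold. It has discrete spectrum and smooth
eigensections.

\medskip
{\bf Theorem 2}: {\it Let $\Phi$ be a symmetric admissible weight with all
degrees equal to $d$. Define numbers $A_q$ by the power series
\begin{equation}\label{gen}
\sum_{q\ge0}A_qt^q=\sum_{r=0}^N\binom{d+1}{N-r}
\left(\frac{(d+3)\,t}{1-2Nt}\right)^r .
\end{equation}
For every $E$, the operator $\Box$ on antisymmetric sections has at most
$\sum_{q\le E}A_q$ eigenvalues in $[0,E]$, counted with multiplicity.}

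\medskip
In our application $d\approx G+\gamma(N-1)$, so the term $r=0$ is the weight
(\ref{weight}). The other terms bound everything that this weight omits. For
$E<1$ the theorem is the classical Kodaira--H\"ormander estimate \cite{Hor}.
The idea of reaching higher eigenvalues by applying such an estimate again to
derivatives has been used for real log-concave measures \cite{CFM,BJ}. Here we
iterate to all orders and keep track of the antisymmetry that survives.

\medskip
{\it Proof.} Let $\Phi$ first be any admissible weight. Set
\[
u_k=\rho_k^{-1}\db_kF,\qquad \Phi^{(k)}=\Phi-\ln\rho_k .
\]
Then $u_k$ is a smooth section of the original bundle tensored with the tangent
bundle of the $k$th factor, so $d_k$ is replaced by $d_k+2$. By the curvature
assumption $\Phi^{(k)}$ is an admissible weight for this bundle, and $\Psi$
satisfies (\ref{adm}). From the definitions,
\begin{equation}\label{normu}
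\sum_k\|u_k\|^2_{\Phi^{(k)}}=Q_\Phi(F).
\end{equation}

We have $\Box F=\sum_k\db_k^*u_k$, where $\db_k^*=-\partial_k+\partial_k\Psi$
and $[\db_j,\db_k^*]=\partial_k\db_j\Psi$. Two integrations by parts on the
closed manifold $X^N$ give the Bochner--Kodaira identity
\[
\|\Box F\|_\Phi^2=\sum_{j,k}\int\Bigl[(\partial_k\db_j\Psi)\,u_k\bar u_j
+\db_ju_k\,\overline{\db_ku_j}\Bigr]e^{-\Psi}.
\]
The first sum is at least $Q_\Phi(F)$ by (\ref{adm}). In the second we use
$\db_ku_j=(\rho_k/\rho_j)\,\db_ju_k$. This is trivial for $j=k$, and for
$j\ne k$ both sides equal $\rho_j^{-1}\db_j\db_kF$. We obtain
\[
\|\Box F\|_\Phi^2\ge Q_\Phi(F)+\sum_kQ_{\Phi^{(k)}}(u_k).
\]
Suppose that $F$ is a combination of eigensections with eigenvalues in $(0,E]$.
Then $\|\Box F\|_\Phi^2\le E\,Q_\Phi(F)$, and therefore
\begin{equation}\label{lower}
\sum_kQ_{\Phi^{(k)}}(u_k)\le(E-1)\sum_k\|u_k\|^2_{\Phi^{(k)}} .
\end{equation}
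On such $F$ the map $F\mapsto(u_k)$ is injective, by (\ref{normu}).

Now let $\Phi$ be symmetric in the first $M$ variables, each of degree $d$. Let
${\cal N}(\Phi,M,E)$ count the eigenvalues in $[0,E]$ on sections antisymmetric
in these variables. It vanishes for $E<0$. The zero modes are polynomials, and
their number is
\begin{equation}\label{zero}
{\cal N}(\Phi,M,0)=\binom{d+1}{M}\prod_{k>M}(d_k+1).
\end{equation}
For $F$ of this symmetry, $u_1,\dots,u_M$ differ only by permutations of the
variables and by signs, so they have equal norms and energies. The section
$u_M$ is antisymmetric in the first $M-1$ variables, and each $u_k$ with $k>M$
is antisymmetric in the first $M$. Apply (\ref{lower}) and the min-max
principle to the image of $F\mapsto(\sqrt M\,u_M,u_{M+1},\dots,u_N)$. This
gives
\begin{equation}\label{rec}
{\cal N}(\Phi,M,E)\le{\cal N}(\Phi,M,0)+{\cal N}(\Phi^{(M)},M-1,E-1)
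+\sum_{k>M}{\cal N}(\Phi^{(k)},M,E-1).
\end{equation}
For $M=0$ the component $u_M$ and the middle term are absent.

We iterate (\ref{rec}), starting from $M=N$. Each step lowers $E$ by $1$. It
either releases a variable from the antisymmetric group, or acts again on one
of the at most $N$ variables already released. The first step is a release. So
there are at most $\binom{q-1}{r-1}N^{q-r}$ sequences of $q\ge1$ steps with $r$
releases. A release produces a factor $d+3$ in (\ref{zero}). Any other step
multiplies (\ref{zero}) by $(d_k+3)/(d_k+1)\le2$, since $d_k\ge2$. The
sequences of length $q\ge1$ thus contribute at most
\[
\sum_{r\ge1}\binom{q-1}{r-1}(2N)^{q-r}(d+3)^r\binom{d+1}{N-r}=A_q .
\]
The empty sequence contributes $A_0$, and sequences longer than $E$ contribute
nothing. \hfill$\blacksquare$

\medskip
To return to the plane with little waste of area, we put two copies of a square
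on the two faces of a thin convex body. Consider $\Lambda_\ell$ with $m$ fixed
fluxes inside it, and the doubled Hamiltonian
\[
H_N^{(2)}=\bigoplus_{N_1+N_2=N}\bigl(H_{N_1}\otimes1+1\otimes H_{N_2}\bigr).
\]

{\bf Lemma 1}: {\it There is a number $G=G(\ell)$, with
$2\ell^2\le\pi G\le2(\ell+4)^2$, such that for $N\ge1$ the eigenvalues of
$H_N^{(2)}$ obey the bound of Theorem 2 with
$d=\lceil G+\gamma(N-1+2m)\rceil$. With $G'=G+2m+2$ we have}
\begin{equation}\label{ground}
d+1\le G'+\gamma N,\qquad H_N^{(2)}\ge\nu N-G' .
\end{equation}

{\it Proof.} Take a smooth even convex function $\theta$ which vanishes on
$[-\ell/2,\ell/2]$ and has $\theta(\ell/2+1)=1$. The surface
\[
X=\{v\in\mathbb R^3:\ \theta(v_1)+\theta(v_2)+v_3^2=1\}
\]
is smooth and convex, so its curvature is nonnegative. It contains two disjoint
flat squares of side $\ell$. Let $\pi G$ be its area. By convexity this is at
most the area of the enclosing box with sides $\ell+2,\ell+2,2$, which is less
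than $2(\ell+4)^2$. By uniformization $X$ is the Riemann sphere, and we place
$z=\infty$ outside the closed squares. On each square let $\zeta$ be an
oriented Euclidean coordinate. Then $z$ is a univalent holomorphic function of
$\zeta$. Mark the $m$ flux points on each square, and let
$\tilde w_1,\dots,\tilde w_{2m}$ be their $z$ coordinates.

Put $G_1=d-\gamma(N-1+2m)\ge G$. Choose a smooth function $\kappa\ge1$ on $X$,
equal to $1$ on both squares, with integral $\pi G_1$. Solving Poisson's
equation on $X$, we find $\varphi$ such that $\partial\db\varphi=\kappa\rho$
and $\varphi-G_1\ln(1+|z|^2)$ is smooth. Define
\begin{align*}
g_\varepsilon(z,z')&=\ln\bigl[|z-z'|^2+\varepsilon(1+|z|^2)(1+|z'|^2)\bigr],\\
\Phi_\varepsilon&=\sum_j\varphi(z_j)+\gamma\sum_{j<k}g_\varepsilon(z_j,z_k)
+\gamma\sum_{j,b}g_\varepsilon(z_j,\tilde w_b).
\end{align*}
The function $g_\varepsilon$ is plurisubharmonic, being the logarithm of a sum
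of squared moduli of holomorphic functions. For $\varepsilon>0$ it differs from
$\ln(1+|z|^2)+\ln(1+|z'|^2)$ by a smooth function on $X^2$. Since $\gamma\ge0$,
the weight $\Phi_\varepsilon$ is admissible, with all degrees equal to $d$.

Consider the configurations with the first $N_1$ particles in one square and
the other $N_2$ in the other. In the coordinates $\zeta$ they form a convex
set. On it, $\Phi_0$ differs from the sum of the two planar weights (\ref{Phi})
by a pluriharmonic function. Indeed $\varphi-|\zeta|^2$ is harmonic, the
holomorphic function $(z(\zeta)-z(\zeta'))/(\zeta-\zeta')$ has no zeros within
a square, and $z-z'$ has no zeros between the squares. The difference is
therefore $2\operatorname{Re}\omega$ with $\omega$ holomorphic. By averaging we
make $\omega$ symmetric within each group of particles.

Multiply a planar test function $F$ by $e^\omega$, extend it by zero,
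antisymmetrize and normalize. By (\ref{form}) this carries the planar norm and
energy to $\|\cdot\|_{\Phi_0}$ and $Q_{\Phi_0}$. Different pairs $(N_1,N_2)$
give disjoint supports. On a finite-dimensional space of such test functions,
the norm and energy for $\Phi_\varepsilon$ converge to those for $\Phi_0$,
because the supports avoid the singularities. By min-max and Theorem 2,
$H_N^{(2)}$ has at most $\sum_{q\le E'}A_q$ eigenvalues in $[0,E]$ for each
$E'>E$. We let $E'$ decrease to $E$.

The first inequality in (\ref{ground}) follows from the definition of $d$. For
the second, $A_q\ne0$ requires $q\ge r\ge N-d-1$ for some $r$, and
$N-d-1\ge\nu N-G'$. \hfill$\blacksquare$

\section{Fractal distribution function}

We now prove (\ref{mainP}). We begin with a single cell, for which the estimate
does not depend on the positions of the fixed fluxes.

\medskip
{\bf Lemma 2}: {\it Let $\ell\ge4$, $\beta\ge1$ and $G=G(\ell)$. Suppose that
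\begin{equation}\label{hyp}
x\le\nu\beta-4,\qquad 36\,\beta G\lambda e^{-\beta}\le1 .
\end{equation}
Then, with any $m$ fixed fluxes in $\Lambda_\ell$,}
\begin{equation}\label{cell}
\Xi(\Lambda_\ell;w)\le\Xi_*\,e^{3\beta m},\qquad
\Xi_*=\bigl(12\beta G\,\lambda^{G+2}\bigr)^{1/2}.
\end{equation}

{\it Proof.} Note that $G\ge10$. We have $\Xi^2=\sum_NT_N$, where
$T_N=e^{xN}\Tr e^{-\beta H_N^{(2)}}$. By P2 with $\tau=1/2$,
\[
\Tr e^{-H_N^{(2)}}\le e^{N/2}2^Ne^{2\ell^2/\pi}\le e^{2N+G}.
\]
Together with (\ref{ground}) and the first condition in (\ref{hyp}), this gives
\begin{equation}\label{crude}
T_N\le\exp\bigl[xN-(\beta-1)(\nu N-G')+2N+G\bigr]\le e^{\beta G'-N}.
\end{equation}
If $m>G$, then $G'\le4m$ and $\Xi^2\le2e^{4\beta m}\le e^{6\beta m}$, which
proves (\ref{cell}).

Let $m\le G$, so that $G'\le4G$. By (\ref{crude}), the terms with $N>4\beta G$
add up to less than $2$. For $1\le N\le4\beta G$ we have $d+3\le9\beta G$. Put
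$t=e^{-\beta}$ and $y=\lambda-1$. The second condition in (\ref{hyp}) implies
\[
2Nt\le\frac12,\qquad \frac{(d+3)\,ty}{1-2Nt}\le\frac12 .
\]
By (\ref{lambda}), the binomial theorem and (\ref{ground}),
\[
e^{xN}\binom{d+1}{N-r}=y^r\lambda^{-\gamma N}\binom{d+1}{N-r}y^{N-r}
\le y^r\lambda^{d+1-\gamma N}\le y^r\lambda^{G'} .
\]
Lemma 1 bounds $\Tr e^{-\beta H_N^{(2)}}$ by the series (\ref{gen}). Hence
$T_N\le\lambda^{G'}\sum_r2^{-r}\le2\lambda^{G'}$, and this also holds for
$T_0=1$. Summing,
\[
\Xi^2\le2(4\beta G+1)\lambda^{G'}+2\le12\beta G\,\lambda^{G+2}\lambda^{2m}.
\]
Since $\lambda\le e^\beta$, the lemma follows. \hfill$\blacksquare$

\subsection*{Upper bound on the pressure}

A smooth localization does not decouple anyons, because a particle assigned to
one region can lie inside another and carry its flux there. This obstruction is
pointed out in \cite{AFS}, where it is avoided by deforming the configuration.
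We keep these fluxes and pay for them with the factor $e^{3\beta m}$ of
Lemma 2.

Assume the hypotheses of that lemma. Cut the plane by a grid into open squares
$\Omega_i$, $i\ge1$, of side $\ell$. The {\it corridor} $U$ is the set of points
at distance less than $1$ from the grid. It covers a fraction at most $4/\ell$
of the plane. Choose real $\vartheta_i\in C_c^\infty(\Omega_i)$, equal to
$\pi/2$ on the concentric square of side $\ell-1$, with gradient bounded by an
absolute constant. Put $\chi_i=\sin\vartheta_i$ and
$\chi_0=\cos\sum_i\vartheta_i$. Then $\chi_0$ is supported in $U$, and
\[
\sum_{i\ge0}\chi_i^2=1,\qquad \sum_{i\ge0}|\db\chi_i|^2\le c_0\,1_U
\]
with an absolute constant $c_0$. Let $N_U=\sum_j1_U(z_j)$ and $a=c_0+4$. We
first estimate the partition function $\Xi_U$ of $H_N+aN_U$ in $\Lambda_L$.

For an assignment $\sigma$ of a label $i\ge0$ to each particle, let
$\psi_\sigma=\psi\prod_j\chi_{\sigma(j)}(z_j)$, and let $M(\sigma)$ be the
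number of labels $0$. We have $\sum_\sigma\|\psi_\sigma\|^2=\|\psi\|^2$. When
we insert $\psi_\sigma$ in (\ref{form}) and sum over $\sigma$, the cross terms
cancel because $\sum_i\chi_i\db\chi_i=0$. The remaining error is at most
$c_0N_U$. Since $N_U\ge M(\sigma)$ on the support of $\psi_\sigma$,
\[
\langle\psi,(H_N+aN_U)\psi\rangle\ge
\sum_\sigma\langle\psi_\sigma,(H_N+4M(\sigma))\psi_\sigma\rangle .
\]
Assignments that differ by a permutation give equal terms. We keep one for each
set of occupation numbers $(M,N_1,N_2,\dots)$ and multiply it by the square
root of its multiplicity. This defines an isometry, so min-max yields
\begin{equation}\label{sectors}
\Xi_U\le\sum_{M,N_1,N_2,\dots}e^{(x-4\beta)M+x\sum_iN_i}\,
\Tr e^{-\beta H_{M,N_1,N_2,\dots}} .
\end{equation}
The operator on the right confines $M$ particles to $U\cap\Lambda_L$ and $N_i$
particles to $\Omega_i$, with symmetry within each group. Only the
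$J\le(L/\ell+2)^2$ cells that meet $\Lambda_L$ occur.

Call the corridor coordinates $w$ and the cell coordinates $z$. Let $A(z)$ be
the Hamiltonian of the corridor particles with fixed fluxes at $z$, and $B(w)$
that of the cell particles with fixed fluxes at $w$. Let $A$ and $B$ be their
direct integrals. Both are nonnegative and $\beta\ge1$, so
$\beta H_{M,N_1,\dots}\ge A+\beta B$ as forms.

Let $R_z(w',w)$ and $R'_w(z,z')$ be the kernels of $e^{-A(z)/2}$ and
$e^{-\beta B(w)/2}$, including the symmetrizers. The operator
$e^{-A/2}e^{-\beta B/2}$ has the kernel $R_z(w',w)R'_w(z,z')$. We apply P3 and
integrate first over $w'$, using (\ref{dia}), which is uniform in $z$. The
result is
\[
\Tr e^{-\beta H_{M,N_1,\dots}}\le
e^{M/2}\int_{(U\cap\Lambda_L)^M}k_M(w)\,\Tr e^{-\beta B(w)}\,dw .
\]
By P1 the sum over the $N_i$ in (\ref{sectors}) now factorizes at fixed $w$.
Each $w_b$ lies in at most one cell, so Lemma 2 bounds the product by
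$\Xi_*^Je^{3\beta M}$. As $e^{x-\beta+1/2}\le1/2$, Eq.~(\ref{bose}) gives
\begin{equation}\label{XiU}
\Xi_U\le\Xi_*^J\sum_Me^{(x-\beta+1/2)M}b_M(U\cap\Lambda_L)
\le\Xi_*^J\,e^{|U\cap\Lambda_L|/\pi}.
\end{equation}

It remains to remove the potential $aN_U$. Its average over translations of the
grid is a constant multiple of $N$, at most $4aN/\ell$. By the Gibbs variational
principle, the logarithm of the partition function is convex in the potential.
So the average of $\ln\Xi_U$ is at least $\ln\Xi(\Lambda_L)$ evaluated at
$x-4a\beta/\ell$. Letting $L\to\infty$ in (\ref{XiU}), we find
\begin{equation}\label{Pup}
P\Bigl(\beta,x-\frac{4a\beta}\ell\Bigr)\le\frac{\pi}{\ell^2}\ln\Xi_*+\frac4\ell
\le\ln\lambda(x)+\frac{C_1\beta}\ell
\end{equation}
with an absolute constant $C_1$. In the last step we used
$\pi G\le2(\ell+4)^2$, and the bounds $\ln\lambda\le\beta$ and
$\ln(12\beta G)\le\beta$, which follow from (\ref{hyp}).

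Now let $\beta,x,\delta$ be as in Theorem 1, and choose
\[
\ell=\frac{\beta}{20\sqrt\delta},\qquad
x'=x+\frac{4a\beta}\ell=x+80a\sqrt\delta .
\]
For $c$ small we have $\ell\ge4$, hence $G\le3\ell^2$. We also have
$x'-x\le\nu$, hence $\lambda(x')\le e\lambda(x)$ by (\ref{calc}). It follows
that
\[
36\beta G\lambda(x')e^{-\beta}\le\frac{108\,e}{400}<1,\qquad
x'\le\nu\ln\lambda(x')\le\nu(\beta+1+\ln c)\le\nu\beta-4 ,
\]
provided $c\le e^{-1-4/\nu}$. Thus (\ref{hyp}) holds at $x'$. From (\ref{Pup})
and (\ref{calc}),
\[
P(\beta,x)\le\ln\lambda(x')+20C_1\sqrt\delta
\le\ln\lambda(x)+\Bigl(\frac{80a}\nu+20C_1\Bigr)\sqrt\delta .
\]

\subsection*{Lower bound on the pressure}

Here we use the known states of the lowest Landau level \cite{DO,LO}. We only
have to show that they fit inside a wall. Take a disc of large radius $R$ and
put $G_R=R^2-R^{3/2}$. Suppose that $\nu(N-1)\le G_R$, and let
$K=\lfloor G_R-\nu(N-1)\rfloor$. Consider $F=Df$, without fixed fluxes, where
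$f$ is a symmetric polynomial of degree at most $K$ in each variable. These
functions form a space of dimension $\binom{N+K}N$.

Fix $z_2,\dots,z_N$ and put $v(z_1)=|f|^2\prod_{k\ge2}|z_1-z_k|^{2\nu}$. The
function
\[
|\zeta|^{2G_R}v(1/\zeta)=|\zeta|^{2(G_R-K-\nu(N-1))}\,
\bigl|\zeta^Kf(1/\zeta,z_2,\dots,z_N)\bigr|^2\prod_{k\ge2}|1-\zeta z_k|^{2\nu}
\]
is subharmonic, since its logarithm is. Its circular means increase with
$|\zeta|$. So the mean of $v$ on the circle $|z_1|^2=\tau$, divided by
$\tau^{G_R}$, is nonincreasing in $\tau$. Under the probability measure
proportional to $|F|^2e^{-\Phi^{\rm pl}}$, the variable $|z_1|^2$ is therefore
stochastically dominated by a Gamma variable with density proportional to
$\tau^{G_R}e^{-\tau}$. This variable has mean and variance $G_R+1$. By
Chernoff's bound, the probability of $|z_1|\ge R-2$ is at most
$\varepsilon_R=e^{-c'R}$ for large $R$, with an absolute $c'>0$.

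Multiply $F$ by $\prod_j\chi(z_j)$, where $\chi$ is smooth and supported in the
disc, $0\le\chi\le1$, $|\db\chi|\le1$, and $\chi=1$ for $|z|\le R-2$. The
product is in the form domain, since cutting off the coincidences at distance
$\eta$ costs an energy $O(\eta^{2\nu})$. By (\ref{form}) its Rayleigh quotient
is at most $N\varepsilon_R/(1-N\varepsilon_R)$. We conclude that, in the disc,
\begin{equation}\label{trial}
H_N\ \text{has at least}\ \binom{N+K}N\ \text{eigenvalues not exceeding}\
\frac{N\varepsilon_R}{1-N\varepsilon_R}.
\end{equation}

Take $N=\lfloor nR^2\rfloor$ with $n=n[h]<1/\nu$. Stirling's formula and
(\ref{calc}) give
\[
\liminf_{R\to\infty}R^{-2}\ln\Xi(\{|z|<R\})\ge xn+{\cal S}[h,n]=\ln\lambda(x).
\]
Finitely many disjoint discs cover the unit square up to an arbitrarily small
area. We dilate them by $L$ and apply P1. This shows that
$P(\beta,x)\ge\ln\lambda(x)$ for all $\beta>0$ and all $x$, and completes the
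proof of (\ref{mainP}).

\section{Fractal von Neumann entropy}

The rest of Theorem 1 follows by convexity. If $x$ changes by at most $1$, or
$\beta$ is replaced by $\beta-1$, then $\delta$ grows at most by the factor
$e^{1/\nu}$. Also $\delta\le c$ forces $\beta\ge2$ when $c$ is small. After
decreasing $c$ we may therefore use (\ref{mainP}) at these neighbouring points.
There $P_L\le P<\infty$.

The function $P_L$ is convex in $x$, and $n_L=\partial_xP_L$. So $n_L$ lies
between the left and right difference quotients of $P_L$ with step $\eta\le1$.
By (\ref{mainP}) and (\ref{calc}),
\[
\limsup_{L\to\infty}\bigl|n_L-n[h]\bigr|
\le\frac{\eta}{2\nu^2}+\frac{C\sqrt\delta}\eta .
\]
The choice $\eta=\delta^{1/4}$ proves (\ref{mainn}).

The energy per flux quantum is $e_L=-\partial_\beta P_L$, the derivative being
taken at fixed $x$. Convexity in $\beta$ gives
$0\le e_L\le P_L(\beta-1,x)-P_L(\beta,x)$. Since $\ln\lambda(x)$ does not depend
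on $\beta$, we get $\limsup_Le_L\le C\sqrt\delta$. The von Neumann entropy of
the Gibbs state is ${\cal S}_L=P_L+\beta e_L-xn_L$, and hence
\[
{\cal S}_L-{\cal S}[h,n[h]]=(P_L-\ln\lambda)+\beta e_L-x\,(n_L-n[h]).
\]
This proves (\ref{mainS}), and with it Theorem 1. \hfill$\blacksquare$

\section{Fractional quantum Hall effect}

The filling factor of the fractons is $f=\pi N/L^2$. At $f=1/\nu$ their fluxes
cancel the external field on average, and an incompressible state was predicted
there \cite{MZ,DO}. In the projected model larger fillings are forbidden by
construction. Likewise, the estimates of \cite{LRY} bound the density within a
class of holomorphic states. Neither determines the energy needed to compress
the gas further. The recent proofs of the Laughlin gap \cite{Laughlin} do give
energy bounds, but for a different Hamiltonian, namely a pseudopotential acting
on electrons in the lowest Landau level.

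Let $E_N(L)$ be the ground state energy of (\ref{H}) in $\Lambda_L$.

\medskip
{\bf Theorem 3}: {\it Let $0<\nu\le1$. If $L\to\infty$ and
$\pi N/L^2\to f<1/\nu$, then $E_N(L)\to0$. For all $N$ and $L$,
\begin{equation}\label{charge}
E_N(L)\ge\nu N-\frac{(L+4)^2}\pi-1 .
\end{equation}
For each fixed chemical potential $0<\mu<\nu$ and all sufficiently large
$\beta$,}
\begin{equation}\label{plateau}
\limsup_{L\to\infty}\Bigl|n_L-\frac1\nu\Bigr|
\le C\Bigl(e^{-\beta\mu/\nu}+\beta^{3/4}e^{-\beta(1-\mu/\nu)/4}\Bigr).
\end{equation}

{\it Proof.} For the first statement, choose finitely many disjoint discs
covering more than the fraction $\nu f$ of the unit square, and dilate them by
$L$. For large $L$ the particles can be shared among the discs so that
$\nu(N_i-1)\le G_{R_i}$ in each. Then (\ref{trial}) and P1 apply.

For (\ref{charge}), use (\ref{ground}) with $\ell=L$, $m=0$ and $2N$ particles,
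$N$ in each copy. This gives $2E_N(L)\ge2\nu N-G(L)-2$.

Finally, for $x=\beta\mu>0$, Eq.~(\ref{lambda}) implies
$e^{x/\nu}\le\lambda\le(2e^x)^{1/\nu}$. Hence
$\delta\le2^{1/\nu}\beta^3e^{-\beta(1-\mu/\nu)}$. By (\ref{calc}),
$0<1/\nu-n[h]\le1/(\nu^2\lambda)$. Now (\ref{plateau}) follows from
(\ref{mainn}). \hfill$\blacksquare$

\medskip
Thus the limiting energy per flux quantum is zero for $f<1/\nu$ and at least
$\nu(f-1/\nu)$ for $f>1/\nu$. The chemical potential jumps by at least
$\nu=2-h$, and the density stays at $1/\nu$ while $\mu$ crosses the interval
$(0,\nu)$. For fermions this is the exact width of the first plateau.

\section{Number theory}

No arithmetic property of $\nu$ was used above. In particular every real number
$f\ge1$, rational or not, is the filling of an incompressible gas of
charge-flux particles.

The fractal index of \cite{Cruz} is, in our notation,
$i_f[h]=(6/\pi^2)\int_{-\infty}^0\ln\lambda\,dx$. We recall its known
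evaluation. The substitution $u=1-1/\lambda$ gives $e^x=u(1-u)^{-\nu}$. If
$u_0\in(0,1)$ solves $u_0=(1-u_0)^\nu$, then
\[
\int_{-\infty}^0\ln\lambda\,dx
=\operatorname{Li}_2(u_0)+\tfrac12\ln u_0\ln(1-u_0)={\cal L}(u_0),
\]
where ${\cal L}$ is the Rogers dilogarithm and ${\cal L}(1)=\pi^2/6$. We can
now recover this number from the Hamiltonian (\ref{H}):
\begin{equation}
\lim_{\beta\to\infty}\frac6{\pi^2}\int_{-\infty}^0P(\beta,x)\,dx
=i_f[h]=\frac{{\cal L}(u_0)}{{\cal L}(1)} .
\end{equation}
Indeed $P\to\ln\lambda$ uniformly for $x\le0$, by (\ref{mainP}). For $x\le-2$
and $\beta\ge1$, property P2 gives $P\le2e^{x+1/2}$. Dominated convergence then
applies.

\section{Conclusions}

We have shown that the distribution (\ref{dist}) and the entropy
(\ref{entropy}) follow from the Schr\"odinger equation of charge-flux particles
in a strong magnetic field, for every class $1\le h<2$. They hold in infinite
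volume and at positive temperature, with exponentially small errors. This
justifies the Landau level projection of \cite{DO}. The same count of excited
states proves incompressibility at filling $1/(2-h)$, with an explicit lower
bound on the width of the plateau.

The parameter $h$ has served only as a label for the class. Its interpretation
as a Hausdorff dimension of paths is neither used nor proved. Our upper bounds
require the field to oppose the reduced fluxes, since for the other orientation
the weight (\ref{Phi}) has $\gamma<0$. We do not claim that the exponent $1/2$
in (\ref{mainP}) is optimal. For fermions at fixed $x$ the true error is of
order $e^{-\beta}$, so the exponent cannot in general exceed $1$. The exact
width of the plateau for $1<h<2$ also remains to be determined.

\end{document}
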